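\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GKdim}{GKdim}
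\renewcommand{\phi}{\varphi}

\begin{document}
\title[Primitive quotients in Weyl algebras]{Embeddings of primitive quotients of classical enveloping algebras into Weyl algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra of classical type, $I$ a primitive ideal of $U(\g)$, and $2n$ the Gelfand--Kirillov dimension of $U(\g)/I$. We prove that $U(\g)/I$ embeds into a Weyl algebra if and only if $I$ comes from a one-dimensional module over a finite $W$-algebra. In this case $n+4$ variables suffice, while at least $n$ are needed. For every rigid nilpotent element we embed $U(\g)$ into the tensor product of the corresponding $W$-algebra and a Weyl algebra, with no localization or completion. The construction uses the counterexample to the Jacobian conjecture in dimension three.
\end{abstract}
\maketitle

\noindent{\em 2020 Math. Subj. Class.:} 17B35, 17B08, 16S32, 14R15

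\section{Introduction}

Realizations of Lie algebras by differential operators with polynomial coefficients are a basic source of representations, both in mathematics and in physics. Such a realization of a simple Lie algebra $\g$ is a homomorphism from $U(\g)$ to a Weyl algebra $A_N$. It turns every $A_N$-module into a $\g$-module. We call a primitive ideal of $U(\g)$ a \emph{Weyl ideal} if it is the kernel of such a homomorphism. Since $A_N$ is a domain, Weyl ideals are completely prime.

In 1974, Conze \cite{Co} showed that ideals induced from characters of parabolic subalgebras are Weyl ideals. M{\oe}glin \cite{M} proved that in type $A$ these exhaust the completely prime primitive ideals. In the other types there are completely prime primitive ideals which are not induced. The annihilator of the metaplectic representation is one of them, and it is a Weyl ideal. For others, realizations were found after inverting a coordinate \cite{J}, or on singular varieties \cite{LSS}. To our knowledge, the problem of determining the Weyl ideals has remained open outside type $A$.

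Primitive ideals are closely related to finite dimensional modules over the finite $W$-algebras $U(\g,f)$, where $f\in\g$ is nilpotent; see \cite{P1,P3,L1,L2}. The ideals coming from one-dimensional modules are called \emph{Losev--Premet ideals}. For classical $\g$, Goodwin, Topley and Westaway \cite{GTW} proved that all of them are induced from Losev--Premet ideals attached to rigid nilpotent orbits. Losev \cite{L1} showed that $U(\g)$ becomes the tensor product of a Weyl algebra and $U(\g,f)$ after completion. Versions with a localization in place of the completion are known for the minimal orbit \cite{P2,Li}. Under the name of inverse Hamiltonian reduction they are also known in type $A$ \cite{BN} and between certain orbits in classical types \cite{FKN}. The inverted elements prevent these results from giving Weyl ideals, because $A_N$ has only scalar units.

In this paper we determine the Weyl ideals for all classical $\g$: they are exactly the Losev--Premet ideals (Theorem \ref{main}). If $\GKdim U(\g)/I=2n$, we obtain an embedding into $A_{n+4}$, which is within four variables of the obvious lower bound. For every rigid $f$ with orbit of dimension $2n$ we construct an embedding
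$$U(\g)\otimes A_4\longrightarrow U(\g,f)\otimes A_{n+4}.$$
The new ingredient is a way to remove an inverted root vector. We absorb it into the differential operators on $SL_2$, and then return to affine space by \'etale maps built from Alp\"oge's counterexample to the Jacobian conjecture \cite{A}. The converse implication is proved for all simple $\g$ by reduction modulo $p$. Here we build on the method of Premet \cite{P4}, who reached the same conclusion when the quotient division ring of $U(\g)/I$ is itself a Weyl skew field. The sufficiency in exceptional types is not settled here.

\section{Primitive ideals from $W$-algebra modules}

Algebras are associative and unital, homomorphisms are unital, and ideals are two-sided. The ground field is $\C$ unless stated otherwise. We write $D(X)$ for the algebra of differential operators on a smooth affine variety $X$, so that $A_n=D(\C^n)$. Since $A_n$ is central simple, every ideal of $R\otimes A_n$ has the form $J\otimes A_n$. Let $\g$ be a semisimple Lie algebra with Killing form $(\cdot,\cdot)$, and $U=U(\g)$. The adjoint orbit of $f\in\g$ is denoted by $\OO_f$.

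\subsection{Hamiltonian reduction}
If $\delta,\rho$ are operators on a vector space $M$ such that $[\delta,\rho]=1$ and $\delta$ is locally nilpotent, then Taylor's formula gives
\begin{equation}\label{taylor}
M=\bigoplus_{i\ge0}\rho^i\ker\delta\cong\C[\rho]\otimes\ker\delta .
\end{equation}

Let $\fu$ be a nilpotent Lie algebra and $\chi\in\fu^*$. Denote by $\fc(\fu)$ the radical of the form $\omega_\chi(x,y)=\chi([x,y])$ on $\fu$. We call $\fu$ \emph{admissible} if $[\fu,\fu]\subset\fc(\fu)$. For a subspace $\mathfrak a$ set $\mathfrak a_\chi=\{x-\chi(x)\mid x\in\mathfrak a\}$. Suppose that $\fu$ is admissible, and that $U(\fu)\to R$ is a homomorphism for which $\ad\fu$ acts locally nilpotently on $R$. Then
$$R(\fu,\chi)=\big(R/R\,\fc(\fu)_\chi\big)^{\ad\fu}$$
is an algebra under multiplication of representatives. The next lemma is a form of the Stone--von Neumann theorem; compare \cite{GG}.

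\begin{lemma}\label{exchange}
Let $\fc(\fu)\subset\fu'\subset\fu$, where $\fu'/\fc(\fu)$ is coisotropic in $\fu/\fc(\fu)$. Then $\fu'$ is admissible, and the natural homomorphism $R(\fu,\chi)\to R(\fu',\chi)$ is bijective.
\end{lemma}

\begin{proof}
Admissibility follows from $\fc(\fu)\subset\fc(\fu')$. By induction on the codimension we may assume that $\fu=\fu'\oplus\C y$ and $\fc(\fu')=\fc(\fu)\oplus\C x$, with $\chi([y,x])=1$. On $M=R/R\,\fc(\fu)_\chi$ consider $\delta=\ad y$ and the right multiplication $\rho$ by $x-\chi(x)$. Then $[\delta,\rho]=1$. By \eqref{taylor}, $\ker\delta$ maps bijectively onto $M/\rho M=R/R\,\fc(\fu')_\chi$.

It remains to show that $v\in\ker\delta$ is $\fu'$-invariant whenever its image is. Let $a\in\fu'$, and use induction on the least $k$ with $(\ad y)^ka=0$. We get $\delta[a,v]=[[y,a],v]=0$. Hence $[a,v]\in\ker\delta\cap\rho M=0$.
\end{proof}

\subsection{Finite $W$-algebras}
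A \emph{$\g$-algebra} is an algebra $R$ with a homomorphism $U\to R$ for which $\ad\g$ acts locally finitely. Let $(e,h,f)$ be an $\fsl_2$-triple in $\g$, possibly zero. Let $\g(i)$ be the eigenspaces of $\ad h$, and $\chi=(f,\cdot)$. Then $\g(\ge1)$ is admissible with radical $\g(\ge2)$, and we set
$$W_f(R)=R(\g(\ge1),\chi),\qquad U(\g,f)=W_f(U).$$
Let $\ell\subset\g(1)$ be Lagrangian and $\fm=\ell\oplus\g(\ge2)$. By Lemma \ref{exchange}, $W_f(R)=(R/R\fm_\chi)^{\ad\fm}$. Put $Q=U/U\fm_\chi$. For a $U(\g,f)$-module $V$ and an ideal $I$ of $U$, define
$$I(V)=\Ann_U\big(Q\otimes_{U(\g,f)}V\big),\qquad I_f=\ker\big(U(\g,f)\to W_f(U/I)\big).$$
Part (a) below is due to Skryabin \cite[Appendix]{P1}. Part (b) is due to Losev \cite[Theorem 1.2.2]{L1}, \cite[Theorem 1.2.2]{L2}, who writes $I_\dagger$ for $I_f$.

\begin{theorem}\label{known}
{\rm(a)} The functor $V\mapsto Q\otimes_{U(\g,f)}V$ is an equivalence onto the category of $\g$-modules on which $\fm_\chi$ acts locally nilpotently. Its inverse is $M\mapsto M^{\fm_\chi}=\{v\in M\mid\fm_\chi v=0\}$, which is therefore exact on this category.

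{\rm(b)} Let $I$ be primitive with associated variety $\overline{\OO}_f$. Then $U(\g,f)/I_f$ is nonzero and finite dimensional. Its simple modules are the finite dimensional simple modules $V$ with $I(V)=I$, and they all have the same dimension $d(I)$.
\end{theorem}

Thus $I$ is a Losev--Premet ideal if and only if $d(I)=1$. For any ideal $I$, part (a) gives $W_f(U/I)=U(\g,f)/I_f$ and $Q/IQ=Q/QI_f$. Tensoring with $V$ and using (a) again, we obtain
\begin{equation}\label{adj}
I\subset I(V)\iff I_fV=0 .
\end{equation}

\subsection{Induced ideals}
Let $\fp$ be a parabolic subalgebra with Levi factor $\fl$, let $M$ be a simple $\fl$-module, and $I_0=\Ann_{U(\fl)}M$. The annihilator of $U\otimes_{U(\fp)}M$ is the ideal \emph{induced} from $I_0$. A nilpotent orbit is \emph{rigid} if it is not Lusztig--Spaltenstein induced from a proper Levi subalgebra. We need the following results of \cite{Co} and \cite[Theorem 1.1]{GTW}, respectively.

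\begin{theorem}\label{induced}
{\rm(a)} If $I$ is induced from $I_0$, then $U/I$ embeds into $A_r\otimes U(\fl)/I_0$, where $r=\dim\g/\fp$.

{\rm(b)} Let $\g$ be simple of classical type, and $I$ a Losev--Premet ideal with associated variety $\overline\OO$. Then $I$ is induced from a Losev--Premet ideal $I_0$ attached to a rigid orbit $\OO_0$ of some $\fl$. The orbit $\OO$ is induced from $\OO_0$, so $\dim\OO=\dim\OO_0+2\dim\g/\fp$.
\end{theorem}

\section{From \'etale maps to Weyl algebras}

In this section $K=SL_2(\C)$, and $T$ is its diagonal torus. Alp\"oge's map $\Phi:\C^3\to\C^3$ (see \cite{A,G}) has the components
$$\aligned
\Phi_1&=(1+xy)^3z+y^2(1+xy)(4+3xy),\\
\Phi_2&=y+3x(1+xy)^2z+3xy^2(4+3xy),\\
\Phi_3&=2x-3x^2y-x^3z .
\endaligned$$
Its Jacobian is $-2$, and $\Phi(0,0,-\frac14)=\Phi(1,-\frac32,\frac{13}2)$. We use the known description of $\Phi$ by cubics with a marked simple root; see \cite{vD}. For $p=(a,b,c)$ set $P_p(\tau)=c\tau^3-2\tau^2+b\tau-2a$. Direct substitution shows that for $x\ne0$ and $p=\Phi(x,y,z)$ we have
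\begin{equation}\label{cubic}
P_p(y+x^{-1})=0,\qquad P_p'(y+x^{-1})=2x^{-1}.
\end{equation}
Also $\Phi(0,y,z)=(z+4y^2,y,0)$.

\begin{lemma}\label{etale}
There exist \'etale morphisms $\C^4\to K\times\C$ and $(K/T)\times\C^2\to\C^4$. Consequently there are embeddings
$$D(K)\otimes A_1\to A_4,\qquad A_4\to D(K/T)\otimes A_2 .$$
\end{lemma}

\begin{proof}
Differential operators pull back along \'etale morphisms, so it suffices to construct the two morphisms.

\medskip
{\bf Claim.} There is an \'etale map $\C^3\to\C^3$ whose image misses a line.

On the curve $\Gamma=\{3bc=4,\ 12a=b^2\}$ we have $c\ne0$, and $P_p$ has a triple root. By \eqref{cubic}, the image of $\Phi$ misses $\Gamma$.

Consider the line $L=\{(1-c,4-3c,c)\mid c\in\C\}$. On it
$$P_p(\tau)=(\tau-1)^2(c\tau+2c-2).$$
Let $(x,y,z)$ be a point of $Z=\Phi^{-1}(L)$. If $x\neq0$, then $y+x^{-1}$ is a simple root of $P_p$. So $c\ne0,\frac23$, this root is $(2-2c)/c$, and \eqref{cubic} gives
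\begin{equation}\label{xy}
x=\frac{2c}{(2-3c)^2},\qquad y=4-\frac{9c}2 .
\end{equation}
If $x=0$, then $c=0$ and $y=4$, so \eqref{xy} still holds. Hence $\Phi_1$ and $\Phi_3$ are polynomials in $y$ on $Z$. The coefficients of $z$ in $\Phi_1,\Phi_3$ are $(1+xy)^3$ and $-x^3$, which generate the unit ideal of $\C[x,y]$. It follows that $z=q(x,y)$ on $Z$ for some polynomial $q$. Set
$$\sigma=\tfrac23(y-1),\quad \eta=\tfrac14(3x\sigma+2),\quad v=z-q+\eta,\quad w=3x-4v^2+2v .$$
Then $(\sigma,v,w)$ is a coordinate system on $\C^3$. By \eqref{xy}, on $Z$ we have $\sigma=2-3c$, $\sigma\eta=1$ and $3x=4\eta^2-2\eta$. Thus $Z\subset\{\sigma v=1,\ w=0\}$.

The curve $\Gamma$ is given by the same equations in the coordinates $(\frac34b,\,c,\,12a-b^2)$. So $Z\subset\alpha(\Gamma)$ for an automorphism $\alpha$ of $\C^3$. The image of $\Phi\circ\alpha\circ\Phi$ misses $L$, which proves the claim.

\medskip
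We now have an \'etale map $\C^3\to(\C^2\setminus0)\times\C$. Taking the first column of a matrix makes $K\times\C$ a principal $\mathbb G_a$-bundle over $(\C^2\setminus0)\times\C$. Its pullback to the affine variety $\C^3$ is trivial. This gives the first morphism.

The variety $K/T$ is the smooth quadric $xy=z(z-1)$. Composing $\Phi$ with affine automorphisms, we get an \'etale map $\Psi:\C^3\to\C^3$ with $\Psi(0,0,0)=\Psi(1,0,0)=0$. The components of $\Psi(z,0,0)$ are divisible by $z(z-1)=xy$. Hence
$$(x,y,z,s,t)\longmapsto\big(x,\ x^{-1}\Psi(z,xs,xt)\big)$$
is a morphism $(K/T)\times\C^2\to\C^4$. It pulls the standard volume form back to a nonzero scalar multiple of $x^{-1}dx\wedge dz\wedge ds\wedge dt$. This form is regular and nowhere zero on $(K/T)\times\C^2$, so the morphism is \'etale.
\end{proof}

Let $E,H,F$ be the standard basis of $\fsl_2$, and fix $\kappa\in\C\setminus0$. For an $\fsl_2$-algebra $R$ and an ideal $I$ of $R$ set
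$$R^\flat=\big(R/R(E-\kappa)\big)^{\ad E},\qquad I^\flat=\ker\big(R^\flat\to(R/I)^\flat\big).$$

\begin{proposition}\label{sl2}
There is a homomorphism $\phi:R\otimes A_4\to R^\flat\otimes A_5$ such that, for all ideals $I\subset R$ and $J\subset R^\flat$,
$$\phi(I\otimes 1)\subset J\otimes A_5\iff I^\flat\subset J .$$
\end{proposition}

\begin{proof}
Rescaling $E$ and $F$, we may assume that $\kappa=1$. Let $\DD=\C[t^{\pm1}][\partial]$, where $\partial=t\frac d{dt}$. We begin with a standard localization; compare \cite{P2,Li}.

\medskip
{\bf Claim 1.} There is a homomorphism $\iota:R\to\DD\otimes R^\flat$ with $\iota(H)=\partial$, such that $\iota(I)\subset\DD\otimes J$ if and only if $I^\flat\subset J$.

Since $\ad E$ is locally nilpotent, the powers of $E$ form a denominator set. Let $R_E$ be the localization, and $C=\bigoplus_{j\in\Z} C_j$ the centralizer of $E$ in $R_E$, graded by $\ad H$. The element $p=-\frac12E^{-1}H$ satisfies $[E,p]=1$. By \eqref{taylor},
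$$R_E=\bigoplus_{i\ge0}p^iC=\bigoplus_{i\ge0}H^iC,\qquad I_E=\bigoplus_{i\ge0}p^i(I_E\cap C).$$
Left multiplication by $E-1$ is locally nilpotent on $R/R(E-1)$. So this module equals its localization $\bigoplus_ip^i\big(C/(E-1)C\big)$, on which $\ad E$ acts as $d/dp$. Hence $R^\flat=C/(E-1)C$, and $I^\flat$ is the image of the graded ideal $I_E\cap C$.

The algebra $R_E$ is the Ore extension of $C$ by the derivation $\ad H$. So we may define $\iota$ on $R_E$ by $H\mapsto\partial$ and $c\mapsto t^j\otimes\bar c$ for $c\in C_j$. The claim follows from the description of $I_E$.

\medskip
{\bf Claim 2.} There is a homomorphism $\psi:R\otimes D(K/T)\to R^\flat\otimes D(K)$ such that $\psi(I\otimes1)\subset J\otimes D(K)$ if and only if $I^\flat\subset J$.

The adjoint action of $\fsl_2$ integrates to an action of $K$ on $R$. For $\xi\in\fsl_2$ let $\xi^L$ be the left invariant vector field on $K$. Let $D(K)_j$ be the eigenspaces of $\ad H^L$. Recall that $D(K/T)=D(K)_0/H^LD(K)_0$.

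For $r\in R$ let $\theta(r)\in R\otimes\C[K]$ be the function $g\mapsto g^{-1}\cdot r$. It commutes with $\C[K]$ and with all $\xi+\xi^L$. Hence $\theta$ extends to an endomorphism of $R\otimes D(K)$ which fixes $\C[K]$ and sends $\xi^L$ to $\xi+\xi^L$. The composite
$$(\iota\otimes1)\theta:R\otimes D(K)\to\DD\otimes R^\flat\otimes D(K)$$
sends $H^L$ to $\zeta=\partial+H^L$. It therefore sends $R\otimes D(K)_0$ into the centralizer of $\zeta$, which is
$$\bigoplus_{j\in\Z}t^{-j}\C[\partial]\otimes R^\flat\otimes D(K)_j\ \cong\ \C[\zeta]\otimes R^\flat\otimes D(K).$$
In this algebra isomorphism, $u\in D(K)_j$ on the right corresponds to $t^{-j}u$ on the left. Bijectivity follows by induction on the degree in $\partial$. Setting $\zeta=0$, we obtain $\psi$.

Write $\theta(r)=\sum_i r_i\otimes u_i$ with linearly independent $u_i\in\C[K]$. The $r_i$ span the $K$-submodule generated by $r$. We have $\psi(r\otimes1)\in J\otimes D(K)$ if and only if the image of $\sum_i\iota(r_i)\otimes u_i$ in $\DD\otimes(R^\flat/J)\otimes D(K)$ is a multiple of $\zeta$ in the centralizer. This image has order zero as a differential operator on $K$, whereas every nonzero multiple of $\zeta$ has positive order. So the condition means that all $\iota(r_i)$ lie in $\DD\otimes J$. Since ideals of $R$ are $K$-stable, Claim 2 follows from Claim 1.

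\medskip
Finally, let $\phi$ be the composite
$$\aligned R\otimes A_4&\to R\otimes D(K/T)\otimes A_2\\
&\xrightarrow{\ \psi\otimes1\ }R^\flat\otimes D(K)\otimes A_2\to R^\flat\otimes A_5,\endaligned$$
where the first and last maps come from the embeddings in Lemma \ref{etale}.
\end{proof}

\section{From $W$-algebra modules to Weyl ideals}

In this section we iterate Proposition \ref{sl2} along a chain of nilpotent orbits. Let $(e,h,f)$ be an $\fsl_2$-triple, possibly zero, with centralizer $\fk$. For $\xi\in\fk$ let $q(\xi)$ be the symmetrized quadratic expression in $\g(1)$ such that
$$[q(\xi),x]\equiv[\xi,x]\pmod{U\g(\ge2)_\chi}\quad\text{for all }x\in\g(1).$$
Then $\xi\mapsto\xi-q(\xi)$ is the usual Lie algebra homomorphism $\fk\to W_f(R)$; see \cite{P2}. Since $W_f(R)$ commutes with $\g(1)$, the resulting adjoint action of $\fk$ is the one induced from $R$.

Let $(E,H,F)$ be the $\fsl_2$-triple of a long root in a simple ideal of $\fk$. Denote by $L(a)$ the simple $\fsl_2$-module of dimension $a+1$. Under the two commuting triples, $\g$ is a sum of modules $L(a)\otimes L(b)$. We call the passage from $f$ to $f+F$ an \emph{elementary step} if
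\begin{equation}\label{step}
b\le a\quad\text{for every summand $L(a)\otimes L(b)$ with $a>0$.}
\end{equation}
This condition appears in \cite{FJLS}. A nilpotent element is \emph{accessible} if it is conjugate to one obtained from $0$ by elementary steps.

Let $\fk_j$ be the eigenspaces of $\ad H$ in $\fk$. Then $\fk_2=\C E$, $\fk_j=0$ for $j>2$, and $\fn=\fk_1\oplus\C E$ is a Heisenberg algebra. Write $\dim\fk_1=2m$. A summand $L(a)\otimes L(b)$ contributes $\max(b-a,0)$ to $\dim\g^f-\dim\g^{f+F}$. So for an elementary step
\begin{equation}\label{dim}
\dim\OO_{f+F}=\dim\OO_f+2m+2 .
\end{equation}
We regard $W_f(R)$ as an $\fsl_2$-algebra through $(E,H,F)$, with $\kappa=(F,E)$.

The next lemma is a case of reduction by stages; compare \cite{GJ}. Its proof adapts the deformation of gradings used by Gomez, Gourevitch and Sahi for Whittaker models \cite{GGS1,GGS2}.

\begin{lemma}\label{stages}
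For an elementary step there is an isomorphism
$$W_f(R)^\flat\cong W_{f+F}(R)\otimes A_m,$$
natural in the $\g$-algebra $R$.
\end{lemma}

\begin{proof}
Set $W=W_f(R)$ and $\chi'=(f+F,\cdot)$. The image of $\fk_1$ in $W^\flat$ satisfies the relations of $A_m$ and acts by locally nilpotent derivations. By repeated use of \eqref{taylor}, $W^\flat$ is the tensor product of $A_m$ and its centralizer $W(\fn,\chi')$. We must identify this centralizer with $W_{f+F}(R)$.

Let $\g(i,j)$ be the joint eigenspaces of $\ad h$ and $\ad H$. Choose Lagrangian subspaces $\ell_0\subset\fk_1$ and $\ell\subset\g(1)$, with $\g(1,>0)\subset\ell\subset\g(1,\ge0)$. Set
$$\fm=\ell\oplus\g(\ge2),\qquad\fm_0=\ell_0\oplus\C E .$$
Then $\fm_0$ is abelian and normalizes $\fm$. The form $\chi'$ is a character of $\fm+\fm_0$ which agrees with $\chi$ on $\fm$.

\medskip
{\bf Claim 1.} $W(\fn,\chi')\cong R(\fm+\fm_0,\chi')$.

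By Lemma \ref{exchange} the left side is $W(\fm_0,\chi')$. For $\xi\in\fm_0$, the element $q(\xi)$ is a combination of products of $x\in\g(1,j)$ and $y\in\g(1,j')$ with $j+j'>0$. Such $x,y$ commute modulo $\fm_\chi$, and one of them lies in $\ell$. So $q(\xi)\in U\fm_\chi$, and the image of $\xi$ in $W=(R/R\fm_\chi)^{\ad\fm}$ is represented by $\xi$ itself.

The right multiplications by $\xi-\chi'(\xi)$, $\xi\in\fm_0$, are endomorphisms of the $\g$-module $R/R\fm_\chi$. By the exactness in Theorem \ref{known}(a),
$$W/W(\fm_0)_{\chi'}=\big(R/R(\fm+\fm_0)_{\chi'}\big)^{\ad\fm}.$$
Taking $\fm_0$-invariants proves the claim.

\medskip
For real $s$ with $0<s\le1$, let $\g^s_\nu$ be the $\nu$-eigenspace of $\ad(h+sH)$. The radical of $\omega_\chi$ on $\g^s_1$ is $\g^f\cap\g^s_1$, because $\ad f$ maps $\g^s_1$ into the dual space $\g^s_{-1}$. On the $f$-invariants of $L(a)\otimes L(b)$ the eigenvalues of $h+sH$ are at most $-a+sb$. Hence \eqref{step} gives
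\begin{equation}\label{radical}
\g^f\cap\g^s_1\subset\C E\quad(s<1),\qquad\g^f\cap\g^1_1=\fk_1 .
\end{equation}
For $0<s<1$ consider the nilpotent subalgebra $\fu_s=\g^s_{\ge1}+\fm_0$.

\medskip
{\bf Claim 2.} The algebra $\fu_s$ is admissible for $\chi'$, with $\fc(\fu_s)=\g^s_{>1}+\fm_0$. Up to natural isomorphism, $R(\fu_s,\chi')$ does not depend on $s$.

We have $[\fu_s,\fu_s]\subset\g^s_{\ge1+s}$, while $(F,\cdot)$ is supported on $\g^s_{2s}$. Since $2s<1+s$, the forms $\omega_{\chi'}$ and $\omega_\chi$ agree on $\fu_s$. The subspace $\fm_0$ lies in the radical because it commutes with $f$. So does $\g^s_{>1}$, because $\chi$ is supported on $\g^s_2$. The first assertion now follows from \eqref{radical}.

The symplectic form on $\fu_s/\fc(\fu_s)$ pairs the $H$-weights $j$ and $-j$. For $s'\neq s$ close to $s$, the algebra $\fu_{s'}$ is the preimage in $\fu_s$ of the part with $j\ge0$ (if $s'>s$) or with $j\le0$ (if $s'<s$). Both parts are coisotropic. As $\fu_s$ changes at only finitely many values of $s$, Lemma \ref{exchange} proves the claim.

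\medskip
For small $s$ we have $\fu_s=\g(\ge2)+\g(1,\ge0)+\fm_0$. The subalgebra $\fm+\fm_0$ contains $\fc(\fu_s)$ and is Lagrangian modulo it. Thus $R(\fu_s,\chi')\cong R(\fm+\fm_0,\chi')$.

Now let $s$ be close to $1$. Then $\g^1_{>1}\subset\fc(\fu_s)\subset\fu_s\subset\g^1_{\ge1}$. Let $N_-,N_0,N_+$ be the dimensions of the parts of $\g^1_1$ with negative, zero and positive $H$-weight. The form $\omega_\chi$ pairs opposite weights, so $N_+=N_-+2m$ by \eqref{radical}. The images of $\fu_s$ and $\fc(\fu_s)$ in $\g^1_1$ have dimensions $N_-+N_0+m$ and $N_-+m$. These add up to $\dim\g^1_1$. Hence the image of $\fu_s$ is coisotropic for the nondegenerate form $\omega_{\chi'}$ on $\g^1_1$. Lemma \ref{exchange} gives
$$R(\fu_s,\chi')\cong R(\g^1_{\ge1},\chi')=W_{f+F}(R).$$
All the maps used are natural in $R$, and the lemma follows.
\end{proof}

\begin{theorem}\label{embedding}
Let $\g$ be semisimple, $f$ accessible and $\dim\OO_f=2n$. There is an embedding
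$$\phi:U\otimes A_4\to U(\g,f)\otimes A_{n+4}$$
such that, for every $U(\g,f)$-module $V$, the preimage of $(\Ann V)\otimes A_{n+4}$ is $I(V)\otimes A_4$. In particular, if $I$ is primitive with associated variety $\overline\OO_f$, then $(U/I)\otimes A_4$ embeds into $\Mat_{d(I)}(A_{n+4})$.
\end{theorem}

\begin{proof}
We construct $\phi$ so that, for all ideals $I\subset U$ and $J\subset U(\g,f)$,
\begin{equation}\label{ideals}
\phi(I\otimes1)\subset J\otimes A_{n+4}\iff I_f\subset J .
\end{equation}
For $f=0$ take the identity. Suppose that $\phi$ is given for $f$, and that $f'=f+F$ is an elementary step. Proposition \ref{sl2} and Lemma \ref{stages} give a homomorphism
$$\phi_1:U(\g,f)\otimes A_4\to U(\g,f')\otimes A_{m+5}.$$
Set $\phi'=(\phi_1\otimes\mathrm{id}_{A_n})\circ\phi$. By \eqref{dim}, the number $n+m+5$ of variables is the required one.

Let $J$ be an ideal of $U(\g,f')$, and write $\phi_1^{-1}(J\otimes A_{m+5})=J_1\otimes A_4$. By \eqref{ideals} and Proposition \ref{sl2},
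$$\phi'(I\otimes1)\subset J\otimes A_{n+m+5}\iff I_f\subset J_1\iff(I_f)^\flat\subset J\otimes A_m .$$
Since $U(\g,f)/I_f=W_f(U/I)$, the naturality in Lemma \ref{stages} gives $(I_f)^\flat=I_{f'}\otimes A_m$. This proves \eqref{ideals} for $f'$.

The statement about $V$ follows from \eqref{ideals} and \eqref{adj}. The last assertion then follows from Theorem \ref{known}(b). Taking $V=U(\g,f)$, we get $\ker\phi=(\Ann_UQ)\otimes A_4$. This is zero, since every nonzero ideal of $U$ meets the center \cite[4.2.2]{D} and the center acts faithfully on $Q$ \cite{P1}.
\end{proof}

We now show that there are enough accessible elements. The two moves on partitions used below are of the kind considered in \cite{JLS}.

\begin{lemma}\label{partitions}
Let $\g=\fso(\mathbb V)$ or $\fsp(\mathbb V)$ be semisimple. Let $\lambda$ be the Jordan type of a nilpotent element of $\g$. If each of $1,2,\dots,\lambda_1$ is a part of $\lambda$, then this element is accessible. In particular, all rigid nilpotent elements are accessible.
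\end{lemma}

\begin{proof}
Let $f\in\g$ have Jordan type $\mu$, with $w_i$ parts equal to $i$. Then $\mathbb V=\bigoplus_iL(i-1)\otimes M_i$, where $\dim M_i=w_i$. Each $M_i$ carries a nondegenerate form, and $\fk$ is the direct sum of the Lie algebras of these forms. We call $i\ge1$ \emph{orthogonal} or \emph{symplectic} according to the type of the form. The orthogonal indices are the odd ones for $\fso(\mathbb V)$ and the even ones for $\fsp(\mathbb V)$.

Let $r_i(\mu)$ be the rank of $f^i$. Then $w_i=r_{i-1}-2r_i+r_{i+1}$. For symplectic $i$ the number $w_i$ is even. For orthogonal $i$ the number $r_i$ is even, being the rank of the alternating form $\langle f^i\cdot,\cdot\rangle$ on $\mathbb V$.

Take $F$ in the summand of $\fk$ acting on $M_i$. There are two moves.
\begin{enumerate}
\item If $i$ is symplectic and $w_i\ge2$, then $F$ has type $(2,1,\dots,1)$ on $M_i$. Adding $F$ replaces $(i,i)$ by $(i+1,i-1)$, and $r_i$ increases by $1$.
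\item If $i$ is orthogonal and $w_i\ge4$, then $F$ has type $(2,2,1,\dots,1)$ on $M_i$. The same replacement is made twice, and $r_i$ increases by $2$.
\end{enumerate}
The other $r_j$ do not change. Both moves are elementary steps. Indeed, $\g\subset\mathbb V\otimes\mathbb V$, so $b\le2$. The value $b=2$ occurs only in $(L(i-1)\otimes M_i)^{\otimes2}$, where $a$ is even.

Set $v_j=r_j(\lambda)-r_j(\mu)$. We always have $v_0=0$, and for $f=0$ all $v_j\ge0$.

\medskip
{\bf Claim.} If all $v_j\ge0$ and $\mu\ne\lambda$, then a move is possible at some $j$ with $v_j>0$.

Let $m_j$ be the multiplicity of $j$ in $\lambda$. Then
\begin{equation}\label{w}
w_j=m_j+2v_j-v_{j-1}-v_{j+1}.
\end{equation}
If $v_j>0$, then $j<\lambda_1$. Hence $m_j\ge1$, and $m_j\ge2$ when $j$ is symplectic.

Let $v=\max_jv_j$, and let $i$ be the least index with $v_i=v$. By \eqref{w}, $w_i\ge2$, so we are done if $i$ is symplectic. Let $i$ be orthogonal, so that $v\ge2$ is even. We may assume that no move at $j=i\pm1$ proves the claim. Then for each such $j$ either $v_j=0$, or $v_j>0$ and $w_j=0$. In the latter case \eqref{w} gives
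$$2v_{i\pm1}\le v+v_{i\pm2}-2 .$$
We have $v_{i+2}\le v$. If $i\ge2$, then $v_{i-2}\le v-2$ by parity and the choice of $i$. So in all cases $v_{i+1}\le v-1$ and $v_{i-1}\le v-2$. Now \eqref{w} gives $w_i\ge4$, which proves the claim.

\medskip
Such a move keeps all $v_j\ge0$, because $v_j$ is even for orthogonal $j$. It decreases $\sum_jv_j$. Starting from $0$ we therefore reach an element of type $\lambda$. These elements form one orbit, since $\lambda$ has the odd part $1$. Finally, rigid orbits satisfy the hypothesis by \cite[Theorem 7.3.5]{CM}.
\end{proof}

\begin{theorem}\label{sufficient}
Let $\g$ be simple of classical type, and $I$ a Losev--Premet ideal with $\GKdim U/I=2n$. Then $(U/I)\otimes A_4$ embeds into $A_{n+4}$.
\end{theorem}

\begin{proof}
Choose $\fp,\fl,I_0,\OO_0$ as in Theorem \ref{induced}(b). Set $r=\dim\g/\fp$, so that $\dim\OO_0=2(n-r)$. The orbit $\OO_0$ is accessible in $[\fl,\fl]$. Indeed, its components in the simple ideals of type $A$ are zero, and Lemma \ref{partitions} applies to the remaining simple ideal, if there is one. The center of $\fl$ acts by scalars modulo $I_0$, and $d(I_0)=1$. By Theorems \ref{induced}(a) and \ref{embedding},
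$$(U/I)\otimes A_4\subset A_r\otimes(U(\fl)/I_0)\otimes A_4\subset A_r\otimes A_{n-r+4}=A_{n+4}.\qedhere$$
\end{proof}

\begin{remark}
If $r\ge4$ in this proof, the auxiliary factor $A_4$ can be taken from $A_r$. Then $U/I$ embeds into $A_n$, which is best possible.
\end{remark}

\section{Weyl ideals versus completely prime ideals}

In this section we prove the converse of Theorem \ref{sufficient}, in all types. We use reduction modulo $p$ as in \cite{P3,P4}. Let us first recall the facts that we need.

Let $\g$ be simple, with simply connected group $G$, and let $\dim\OO_f=2n$. A finitely generated subring of $\C$ admits a homomorphism to $\mathbb F_p$ for infinitely many primes $p$; see \cite[Section 4]{P3}. Let $p$ be large, $\kk=\overline{\mathbb F}_p$ and $U_\kk=U(\g_\kk)$. The algebra $U_\kk$ is finite over its $p$-center $Z_p$. The maximal ideals of $Z_p$ are parametrized by the $p$-characters, which are the elements of $\g_\kk^*$. We use two results.
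\begin{enumerate}
\item[(i)] The algebra $U_\kk^{G_\kk}$ is generated by the reductions of generators of the center of $U$. If it acts on a simple module through the character of a weight defined over $\mathbb F_p$, then the $p$-character of this module is nilpotent \cite{V}.
\item[(ii)] If $M$ is a finite dimensional module with $p$-character $\chi=(f,\cdot)$, then $\dim M=p^n\dim M^{\fm_\chi}$ \cite[Section 2]{P1}.
\end{enumerate}

\begin{proposition}\label{necessary}
For any simple $\g$, every Weyl ideal is a Losev--Premet ideal.
\end{proposition}

\begin{proof}
Let $\phi:U\to A_N$ have primitive kernel $I$, with associated variety $\overline\OO_f$ of dimension $2n$. Set $B=\phi(U)$ and $d=d(I)$. Fix a degree-lexicographic order on the monomials of $A_N$. Let $\nu(u)\in\Z^{2N}$ be the exponent of the leading monomial of $u\ne0$. Then $\nu(uu')=\nu(u)+\nu(u')$.

\medskip
{\bf Claim 1.} There are $b_1,\dots,b_{2n}\in B$ with linearly independent $\nu(b_i)$.

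Let $r$ be the dimension of the rational span of $\nu(B\setminus0)$. Choose $2N-r$ of the standard generators of $A_N$ whose exponents are independent modulo this span. Comparing leading terms, we see that the ordered monomials in these generators are linearly independent over $B$. Comparing growth, we get $2N\ge\GKdim B+2N-r$. So $r\ge2n$, as claimed.

\medskip
By Theorem \ref{known}(b) and Wedderburn's principal theorem, $U(\g,f)/I_f$ contains a unital copy of $\Mat_d(\C)$. So there are $u_{ij}\in U$, $1\le i,j\le d$, with
\begin{equation}\label{units}
\aligned &[\fm,u_{ij}]\subset U\fm_\chi,\\
&u_{ij}u_{kl}\equiv\delta_{jk}u_{il},\qquad\sum_iu_{ii}\equiv1\pmod{I+U\fm_\chi}.\endaligned
\end{equation}
Let $\Sigma$ be a basis, compatible with the filtration, of a large finite dimensional filtered piece of $I$. Its span is $G$-stable, it generates $I$, and its symbols generate $\gr I$.

Choose a finitely generated subring $\Lambda\subset\C$ over which all our data are defined. These are $f$, $\fm$, $\phi$, the set $\Sigma$ with the $G$-action on its span, preimages in $U$ of the $b_i$, and the relations \eqref{units}. We include a weight defining the central character of $I$, and the relations expressing this character in terms of $\Sigma$. We also invert the leading coefficients of the $b_i$.

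Reduce by a homomorphism $\Lambda\to\mathbb F_p\subset\kk$, with $p>d$ large. The ideal $I_\kk$ generated by $\Sigma$ is $G_\kk$-stable. The image $B_\kk$ of $U_\kk/I_\kk$ in $A_N(\kk)$ is a domain. The ordered monomials in the $b_i$ still have distinct leading terms, so $\GKdim B_\kk\ge2n$.

\medskip
{\bf Claim 2.} The $p$-characters of the simple $B_\kk$-modules form the set $\overline{G_\kk\chi}$.

Let $X\subset\g_\kk^*$ be the zero set of the reduced symbols of $\Sigma$. For large $p$, the set $X$ is irreducible of dimension $2n$, it contains $\chi$, and $\dim G_\kk\chi\ge2n$. Indeed, these conditions hold over $\C$ and are constructible on $\operatorname{Spec}\Lambda$.

Let $Y$ and $Y'\subset Y$ be the supports of $U_\kk/I_\kk$ and $B_\kk$ over $Z_p$. The set $Y$ is $G_\kk$-stable. By (i) it is a union of nilpotent orbits, hence a cone. Since $\gr Z_p$ consists of the $p$-th powers in $S(\g_\kk)$, the zero set of $\gr I_\kk$ is the asymptotic cone of $Y$, which is $Y$ itself. So $Y'\subset Y\subset X$. As $\dim Y'=\GKdim B_\kk\ge2n$, the three sets coincide. Hence $X$ is $G_\kk$-stable and equals $\overline{G_\kk\chi}$.

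\medskip
{\bf Claim 3.} The PI-degree $q$ of $B_\kk$ is a power of $p$.

The quotient division ring $\Delta$ of $A_N(\kk)$ has dimension $p^{2N}$ over its center $Z$. The domain $B_\kk Z$ is finite dimensional over $Z$, so it is a division subalgebra of $\Delta$. It satisfies the same multilinear identities as $B_\kk$, so it has dimension $q^2$ over its own center. Thus $q^2$ divides $\dim_ZB_\kk Z$, which divides $p^{2N}$.

\medskip
The center of $B_\kk$ is finite over the image of $Z_p$, and $B_\kk$ is Azumaya over a dense open subset of the spectrum of its center. By Claim 2, $B_\kk$ has a simple module of dimension $q$ with $p$-character in $G_\kk\chi$. Twisting by an element of $G_\kk$, we get a $U_\kk/I_\kk$-module $M$ of dimension $q$ with $p$-character $\chi$.

By (ii) and Claim 3, $\dim M^{\fm_\chi}$ is a power of $p$. By \eqref{units}, the $u_{ij}$ make $M^{\fm_\chi}$ a module over $\Mat_d(\kk)$. Hence $d$ divides a power of $p$. Since $p>d$, we conclude that $d=1$.
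\end{proof}

Combining Theorem \ref{sufficient} with Proposition \ref{necessary}, and noting that $\GKdim A_N=2N$, we obtain our main result.

\begin{theorem}\label{main}
Let $\g$ be a simple Lie algebra of classical type, and $I$ a primitive ideal of $U(\g)$ with $\GKdim U(\g)/I=2n$. Then $U(\g)/I$ embeds into some Weyl algebra $A_N$ if and only if $I$ is a Losev--Premet ideal. In this case the least such $N$ satisfies $n\le N\le n+4$.
\end{theorem}

For classical $\g$ every finite $W$-algebra has a one-dimensional module \cite[Theorem 1.2.3]{L1}. So every nilpotent orbit closure is the associated variety of a Weyl ideal. For classical $\g$ and integral central character, $d(I)$ equals the Goldie rank of $U/I$ \cite{L3}. Hence in this case the Weyl ideals are exactly the completely prime primitive ideals. For general central characters the two classes differ. If $\g=\fsp_{2l}$ with $l\ge3$, Premet's completely prime primitive ideal with infinitesimal character $\rho/2$ has $d(I)>1$; see \cite[Remark 4.3]{P4} and \cite{LP}. By Proposition \ref{necessary}, the corresponding domain embeds into no Weyl algebra.

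For exceptional $\g$, Theorems \ref{induced}(a) and \ref{embedding} show that ideals induced from Losev--Premet ideals of accessible orbits are Weyl ideals. This does not give a classification. We have no analogue of Lemma \ref{partitions} for these types, and Theorem \ref{induced}(b) is known to fail there \cite{BG}. We also do not know whether $n+4$ can always be lowered to $n$ in Theorem \ref{main}.

\end{document}
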